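\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\newtheorem{rmk}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\CP}{\mathbb{CP}^2}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\om}{\omega}
\newcommand{\ep}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\DeclareMathOperator{\Area}{Area}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}

\title{\sc Least-area surfaces in homotopy classes\\ and the smooth topology of four-manifolds}
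\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sacks and Uhlenbeck showed that the second homotopy group of a closed simply connected Riemannian manifold is generated by least-area spheres. We determine exactly which closed simply connected four-manifolds contain infinitely many such spheres for a generic metric: they are those that are not a connected sum of copies of $\CP$, $\CPb$ and a homotopy sphere. On these manifolds the reciprocals of the areas have infinite sum. In particular, the answer depends on the smooth structure.

For incompressible surfaces in generic four-manifolds, we replace the hypothesis $\pi_2=0$ in the theorem of Schoen-Yau and Sacks-Uhlenbeck by conditions on the intersection form. For example, every homotopy class of sections of an oriented sphere bundle over a closed surface of genus at least two contains a least-area immersion.
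\end{abstract}

\section{Introduction}

\subsection{Overview}

Which homotopy classes of maps from a closed surface to a closed Riemannian manifold $N$ contain a map of least area? The difficulty is that a minimising sequence can shed spheres and converge to a map in another class. The classical existence theorems are worded so as to allow for this. Sacks-Uhlenbeck \cite{SU} find least-area spheres in enough classes to generate $\pi_2(N)$ as a $\pi_1(N)$-module. Schoen-Yau \cite{SY} and Sacks-Uhlenbeck \cite{SU2} minimise area among incompressible maps with a prescribed action on $\pi_1$, and this fixes the homotopy class when $\pi_2(N)=0$. The flow of Rupflin and Topping \cite{RT} deforms an incompressible map to a branched minimal immersion, subject to the same proviso.

The loss of spheres is described by decomposition theorems \cite{SiY,DK,CT}, and it really occurs \cite{Fu}. These theorems do not tell us whether more than finitely many classes escape it. In dimension five and above there are open sets of metrics for which only finitely many do (Appendix \ref{finite_sect}).

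In this paper we show that dimension four is different. Here the intersection form can force the pieces of a minimising configuration to meet, and two pieces that meet at a generic angle can be joined by a neck which lowers the area. When one of the pieces is a sphere, the joined surface has the same genus as the other piece, so it is a legitimate competitor. Comparing this constraint with a count of lattice points gives infinitely many least-area surfaces of one fixed topological type. For spheres in simply connected manifolds it also identifies all the exceptions.

\subsection{Statement of the results}

All manifolds and metrics are smooth. The target $(N,G)$ is closed and connected, and except in Appendix \ref{finite_sect} it is oriented and four-dimensional. A property is \emph{generic} if it holds on a residual set of metrics in the $C^\infty$ topology.

A \emph{branched minimal immersion} is a nonconstant weakly conformal harmonic map. Any such map from a closed connected surface is a branched cover of a \emph{prime}, that is, somewhere injective, one, whose domain may be nonorientable. A prime map is determined up to reparametrisation by its image \cite{GOR,Mo1}. By a \emph{least-area sphere} we mean the image of a prime branched minimal immersion $S^2\to N$ that minimises area in its homotopy class. Multiple covers are therefore not counted.

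\begin{thm}\label{spheres}
Let $N$ be a closed simply connected four-manifold.
\begin{enumerate}
\item[(i)] Suppose that $N$ is not diffeomorphic to $p\,\CP\,\#\,q\,\CPb\,\#\,X$ for any $p,q\geq0$ and any homotopy four-sphere $X$. Then for a generic metric, $N$ contains infinitely many least-area spheres. They are immersed, and
$$\sum_{S\text{ a least-area sphere}}\frac1{\Area(S)}=\infty.$$
\item[(ii)] If $N$ is diffeomorphic to such a connected sum, then there is a nonempty open set of metrics for which $N$ contains exactly $p+q$ least-area spheres.
\end{enumerate}
\end{thm}

In case (i), the number $n(T)$ of least-area spheres with area at most $T$ therefore satisfies $\limsup_{T\to\infty} n(T)(\log T)^{1+\ep}/T=\infty$ for every $\ep>0$.

Part (i) applies whenever the intersection form is even and nonzero, as for $S^2\times S^2$ and the $K3$ manifold. It also applies to every simply connected projective surface with $b^+>1$, since by Donaldson \cite{Do} such a surface is not a connected sum of two manifolds with $b^+>0$. In view of Freedman's classification \cite{Fr}, least-area spheres thus distinguish smooth structures.

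\begin{cor}
The manifolds $K3\,\#\,\CPb$ and $3\,\CP\,\#\,20\,\CPb$ are homeomorphic. A generic metric on the first has infinitely many least-area spheres, while the second carries a nonempty open set of metrics with exactly $23$.
\end{cor}

We turn to higher genus, and now allow any fundamental group. Let $M$ be a closed oriented surface of genus at least two, and let $u_0:M\to N$ be \emph{incompressible}, meaning that it is injective on $\pi_1$. Two maps have \emph{the same action on $\pi_1$} if their induced homomorphisms agree up to a change of basepoint. We write $[u]\in H_2(N;\R)$ for the class of a map $u$, a dot for the intersection form, and
$$\La\subset H_2(N;\R)$$
for the image of $\pi_2(N)$, which is a lattice in its span. A map with the same action as $u_0$ can be homotoped to agree with $u_0$ outside a disc. The classes of such maps therefore make up the coset $[u_0]+\La$.

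We call $\be\in[u_0]+\La$ \emph{realised} if the infimum of the area, over all maps of class $\be$ with the same action as $u_0$, is attained by a smooth minimal immersion without branch points. This immersion has least area in its homotopy class.

\begin{thm}\label{incomp}
For a generic metric on a closed oriented four-manifold $N$, the following hold for every such $M$ and $u_0$.
\begin{enumerate}
\item[(i)] If $\be\in[u_0]+\La$ satisfies $(\be-\al)\cdot\al\neq0$ for all nonzero $\al\in\La$, then $\be$ is realised.
\item[(ii)] If no element of $[u_0]+\La$ is orthogonal to $\La$, then there exists $c>0$ such that for all large $T$, at least $cT$ classes are realised by immersions of area at most $T$.
\end{enumerate}
Moreover, for each of these classes there exists $\delta>0$ with the following property. Start the flow of \cite{RT} from a smooth map of that class with the same action as $u_0$, and with energy less than $\delta$ above the least area. Then the flow is smooth for all time, and it subconverges modulo diffeomorphisms, without bubbling, to a branched minimal immersion homotopic to the initial map.
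\end{thm}

\begin{cor}\label{ruled}
Let $N$ be an oriented $S^2$-bundle over $M$. For a generic metric on $N$, every section is homotopic to a minimal immersion that has least area in its homotopy class.
\end{cor}

\begin{rmk}
Genericity cannot be dropped. Give $M\times S^2$ a product metric, and consider the graph of a map $M\to S^2$ of degree one. Integration of the K\"ahler form shows that the infimum of the area in its class is $\Area(M)+\Area(S^2)$. A minimiser would be holomorphic, and would yield a holomorphic map of degree one from a surface of positive genus to $S^2$. No such map exists.

Note also that Theorem \ref{spheres}(ii) concerns only spheres of least area. We do not address whether those manifolds, $S^4$ among them, contain infinitely many minimal spheres of other kinds.
\end{rmk}

The closest earlier work is that of Moore \cite{Mo2} and White \cite{Wh2}. They combine transversality with Morgan's criterion \cite{Mor} for a pair of planes to minimise area, and conclude that for generic metrics the area-minimising two-dimensional integral cycles are embedded. Our local input is the same as theirs. In their setting the genus is free, and every double point is traded for a handle. Here the genus is fixed, so a minimiser keeps its own double points, and only the crossings between different components can be used. Exclusion of bubbling by a strict gluing inequality goes back to Siu-Yau \cite{SiY} and Brezis-Coron \cite{BC}, and disjointness of minimising spheres in three-manifolds to Meeks-Yau \cite{MY}. The special role of dimension four is analogous to that of dimension two for minimal geodesics, and Theorem \ref{spheres}(ii) is modelled on Hedlund's example \cite{He}.

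Min-max methods have recently produced classical minimal surfaces in higher codimension \cite{CZ,HC}, and four embedded minimal spheres in $S^3$ \cite{WZ,Four}. The surfaces found here are of a different kind: they minimise area, and infinitely many of them have the same genus.

The paper is organised as follows. Section \ref{glue_sect} contains the gluing inequality. In Section \ref{min_sect} we construct minimisers in classes that cannot be split, and prove Theorem \ref{incomp}. Section \ref{count_sect} contains the counting argument for Theorem \ref{spheres}(i). Appendix \ref{generic_sect} verifies that our hypothesis on the metric is generic, and Appendix \ref{finite_sect} proves Theorem \ref{spheres}(ii).

\section{A strict gluing inequality}\label{glue_sect}

In this section we show that a minimal sphere which crosses another minimal surface can be absorbed into it with a strict loss of area. First we specify the metrics for which this works.

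Let $P$ and $Q$ be two-planes in a Euclidean space, with orthonormal bases $(e_1,e_2)$ and $(f_1,f_2)$. They are \emph{isoclinic} if the matrix $(\langle e_i,f_j\rangle)$ is a multiple, possibly zero, of an orthogonal matrix. A minimal immersion of a closed, possibly disconnected, surface is \emph{simple} if its components are prime and have different images.

\begin{defn}\label{regular}
A metric $G$ on $N$ is \emph{regular} if
\begin{enumerate}
\item[(a)] no prime branched minimal immersion of a closed surface has a branch point;
\item[(b)] the self-intersections of every simple minimal immersion of a closed surface are transverse double points, at which the two tangent planes are not isoclinic.
\end{enumerate}
\end{defn}

Regular metrics are generic, by the work of Moore and White; see Appendix \ref{generic_sect}. We will prove Theorems \ref{spheres}(i) and \ref{incomp} for every regular metric.

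\begin{lemma}\label{glue}
Let $G$ be regular, let $\Sigma$ be a closed connected oriented surface, and let $u:\Sigma\to N$ and $\om:S^2\to N$ be minimal immersions. Suppose either that their images are different but not disjoint, or that their images coincide and are not embedded. Then there is a Lipschitz map $v:\Sigma\to N$, equal to $u$ outside a disc, such that
$$[v]=[u]+[\om]\qquad\text{and}\qquad \Area(v)<\Area(u)+\Area(\om).$$
\end{lemma}

We deduce this from a Euclidean statement, which is a form of Morgan's criterion \cite{Mor}. We include its proof because the competitor has to be an annulus.

\begin{lemma}\label{annulus}
Let $P,Q\subset\R^4$ be oriented two-planes through the origin that are not isoclinic. Then there is a smooth map of an oriented annulus into $\R^4$, with area less than $2\pi$, whose oriented boundary consists of the positively oriented unit circles of $P$ and $Q$.
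\end{lemma}

\begin{proof}[Proof of Lemma \ref{annulus}]
Take positive orthonormal bases as above, and set $a=\frac12(e_1-ie_2)$ and $b=\frac12(f_1-if_2)$ in $\C^4$. The unit discs of $P$ and $Q$ are parametrised positively by $z\mapsto2\re(az)$ and $w\mapsto2\re(bw)$. For the complex bilinear extension $(\cdot,\cdot)$ of the inner product,
$$4(a,b)=\langle e_1,f_1\rangle-\langle e_2,f_2\rangle-i\big(\langle e_1,f_2\rangle+\langle e_2,f_1\rangle\big),$$
and this is nonzero because the planes are not isoclinic. Rotating $(f_1,f_2)$ multiplies $b$ by a unit complex number, so we may assume that $\kappa:=(a,b)>0$.

Consider the annulus $\{zw=e^{-L},\ |z|\leq1,\ |w|\leq1\}$ with its complex orientation, and write $z=e^{-s+i\theta}$ with $s\in[0,L]$. Define
$$h(s,\theta)=2\re\big(c(s)e^{i\theta}\big),\qquad c(s)=\frac{a\sinh(L-s)+\bar b\sinh s}{\sinh L}.$$
Then $h=2\re(az)$ on $|z|=1$ and $h=2\re(bw)$ on $|w|=1$, so $h$ has the required oriented boundary. Since $c''=c$ and $|a|^2=|b|^2=\frac12$,
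$$\Area(h)\leq\frac12\iint\big(|h_s|^2+|h_\theta|^2\big)\,ds\,d\theta
=2\pi\int_0^L\big(|c'|^2+|c|^2\big)\,ds=2\pi\,\frac{\cosh L-2\kappa}{\sinh L}.$$
The right-hand side is less than $2\pi$ as soon as $e^{-L}<2\kappa$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{glue}]
The union of the two images is the image of a simple minimal immersion. In either case it has a double point $y$ at which one sheet is covered by $u$ and the other by $\om$. By regularity, the tangent planes of these sheets are not isoclinic.

Choose positive coordinates on $\Sigma$ and on $S^2$, centred at the corresponding preimages of $y$, in which $du(0)$ and $d\om(0)$ are isometric. Use normal coordinates at $y$. As $r\to0$, the maps $r^{-1}u(r\,\cdot)$ and $r^{-1}\om(r\,\cdot)$ differ from their linearisations by $O(r)$ in $C^1$ on the unit disc.

Remove the discs of radius $r$ from both domains. This removes area $2\pi r^2+O(r^3)$. Insert the annulus $rh$ from Lemma \ref{annulus}, and join its boundary circles to the two cut curves by linear interpolation. This adds area $r^2\Area(h)+O(r^3)$. For small $r$ the total area has decreased. The new domain is the oriented connected sum $\Sigma\,\#\,S^2\cong\Sigma$. The modification takes place in a ball of $N$, so the homology class is $[u]+[\om]$.
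\end{proof}

\section{Minimisation in the nonbubbling case}\label{min_sect}

From here until the end of Section \ref{count_sect}, the metric $G$ is regular. For $\al\in\La$, let $A(\al)$ be the infimum of the area over Lipschitz maps $S^2\to N$ of class $\al$.

Given an incompressible map $u_0:M\to N$, let $\cF$ be the set of Lipschitz maps $v:M\to N$ such that $v\circ f$ has the same action as $u_0$ for some orientation-preserving diffeomorphism $f$. For $\be\in[u_0]+\La$, let $B(\be)$ be the infimum of the area over maps in $\cF$ of class $\be$. Allowing $f$ does not change this infimum.

Fix a norm on $H_2(N;\R)$. Joining surfaces by paths, and integrating closed two-forms, we find that
\begin{equation}\label{subadd}
\begin{gathered}
A(-\al)=A(\al),\qquad A(\al+\al')\leq A(\al)+A(\al'),\qquad B(\be+\al)\leq B(\be)+A(\al),\\
C^{-1}|\al|\leq A(\al)\leq C|\al|.
\end{gathered}
\end{equation}
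Both $A$ and $B$ are also infima of the energy $E(v,g)=\frac12\int|dv|^2d\mu_g$, taken over smooth maps $v$ and constant curvature metrics $g$ on the domain. Indeed, $\Area(v)\leq E(v,g)$, and Lipschitz maps can be approximated by smooth ones uniformly and in $H^1$. For smooth $v$, the energy with respect to the conformal class of $v^*G+\ep g$ tends to $\Area(v)$ as $\ep\to0$.

\begin{defn}
A nonzero class $\al\in\La$ is \emph{indecomposable} if $A(\al)<A(\al-\al')+A(\al')$ for all $\al'\in\La\setminus\{0,\al\}$. We write $\cP$ for the set of these classes. A class $\be\in[u_0]+\La$ is \emph{indecomposable} if $B(\be)<B(\be-\al)+A(\al)$ for all $\al\in\La\setminus\{0\}$.
\end{defn}

The next two propositions show that indecomposable classes contain minimisers. The arguments follow standard lines (cf.\ \cite{SiY,DK,CT}).

\begin{prop}\label{sphere_exist}
Every $\al\in\cP$ is represented by a prime minimal immersion $\om_\al:S^2\to N$ of area $A(\al)$.
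\end{prop}

\begin{proof}
Write $\#\Gamma$ for the infimum of the energy in a free homotopy class $\Gamma$ of maps $S^2\to N$. We use two facts from \cite[Section 5]{SU}. First, $\#\Gamma\geq\ep>0$ for all nontrivial $\Gamma$. Second, if $\Gamma$ contains no minimising harmonic map, then for each $\delta>0$ it splits as a sum of two nontrivial classes with $\#\Gamma_1+\#\Gamma_2<\#\Gamma+\delta$.

Take $\delta<\ep/2$ and split repeatedly. Once there are $k$ pieces we have $k\ep\leq\#\Gamma+k\delta$, so the process stops with $k\leq2\#\Gamma/\ep$. Thus $\al$ is the total class of a bounded number of harmonic spheres whose total energy is as close to $A(\al)$ as we wish. Harmonic spheres of bounded energy subconverge to a bubble tree, with no loss of energy or of homology class \cite{Pa}. Hence there are finitely many nonconstant harmonic spheres of total class $\al$ and total area $A(\al)$.

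None of them has class zero, since it could be discarded to lower the area. As $\al$ is indecomposable, there is only one. It does not factor through a projective plane, because $\al\neq0$. It is not a multiple cover of a sphere, because that would decompose $\al$. So it is prime, and by regularity it is an immersion.
\end{proof}

We choose these maps so that $\om_{-\al}$ is $\om_\al$ with the opposite orientation, and write $S_\al$ for the image of $\om_\al$. Each $S_\al$ is a least-area sphere, and $S_\al=S_{\al'}$ only if $\al'=\pm\al$.

For maps from $M$ we use the flow introduced in \cite{RT},
\begin{equation}\label{flow}
\partial_tu=\tau_g(u),\qquad \partial_tg=\frac{\eta^2}4\re\big(P_g\Phi(u,g)\big).
\end{equation}
Here $g$ is hyperbolic, $\eta>0$ is a constant, $\tau_g$ is the tension field, $\Phi$ is the Hopf differential, and $P_g$ is the $L^2$ projection onto holomorphic quadratic differentials.

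Say that a sequence of maps \emph{concentrates} at $x$ if the upper limit of its energy on every neighbourhood of $x$ is at least $\ep_0$. For a suitable $\ep_0=\ep_0(N,G)>0$, the following is proved in \cite{Ru} and \cite[Section 3]{RT}.
\begin{enumerate}
\item[(F1)] For smooth incompressible initial data, \eqref{flow} has a global weak solution with nonincreasing energy, and the solution is smooth away from finitely many times. As a singular time is approached, $g(t)$ converges smoothly, while $u(t)$ converges smoothly away from a nonempty finite set of points, at which it concentrates along a sequence of times. There are times $t_j\to\infty$ along which $\tau_g(u)$ and $P_g\Phi(u,g)$ tend to zero in $L^2$.
\item[(F2)] Suppose that $u_j$ are smooth and incompressible, that $g_j$ are hyperbolic, that $E(u_j,g_j)$ is bounded, and that $\tau_{g_j}(u_j)$ and $P_{g_j}\Phi(u_j,g_j)$ tend to zero in $L^2$. After passing to a subsequence and pulling back by orientation-preserving diffeomorphisms, $g_j$ converges smoothly, and $u_j$ converges to a weakly conformal harmonic map in $W^{1,p}_{loc}$, for every $p<\infty$, away from the finitely many points where it concentrates.
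\end{enumerate}
Define the threshold
$$B^*(\be):=\min\Big\{B(\be)+\ep_0,\ \inf_{\al\in\La\setminus\{0\}}\big(B(\be-\al)+A(\al)\big)\Big\}.$$
By \eqref{subadd}, only finitely many $\al$ are relevant in the infimum. So $B^*(\be)>B(\be)$ whenever $\be$ is indecomposable.

\begin{prop}\label{body_exist}
Let $\be\in[u_0]+\La$ be indecomposable. If $u\in\cF$ is smooth, of class $\be$, and $E(u,g)<B^*(\be)$, then the flow starting at $(u,g)$ is smooth for all time. It subconverges modulo diffeomorphisms, in $W^{1,p}(M)$ for every $p<\infty$, to a branched minimal immersion homotopic to $u$. Furthermore, $\be$ is realised.
\end{prop}

The proof rests on the following observation.

\begin{lemma}\label{noconc}
Let $u_j\in\cF$ be smooth maps of class $\be$, and let $g_j$ be smoothly convergent metrics with $\sup_jE(u_j,g_j)<B^*(\be)$. Suppose that $u_j$ converges in $H^1_{loc}$ away from a finite set. Then $u_j$ does not concentrate at any point.
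\end{lemma}

\begin{proof}[Proof of Lemma \ref{noconc}]
Suppose that it concentrates at $x$. Put $E_1=\sup_jE(u_j,g_j)$ and let $\delta>0$. The limit map has finite energy. So for some small $r$ and all large $j$, the energy of $u_j$ on the coordinate annulus $D_{2r}\setminus D_r$ around $x$ is at most $\delta$. Fix such a $j$ for which the energy on $D_r$ is at least $\ep_0-\delta$.

For some $\rho\in(r,2r)$, the loop $u_j|_{\partial D_\rho}$ has length at most $C\sqrt\delta$, and so bounds a disc of area at most $C\delta$. Cut along $\partial D_\rho$ and cap both pieces with this disc. We obtain a sphere $w$ of some class $\al$ and a map $v\in\cF$ of class $\be-\al$, with
$$\Area(v)+\Area(w)\leq E_1+C\delta,\qquad \Area(v)\leq E_1-\ep_0+C\delta.$$
The first inequality if $\al\neq0$, and the second if $\al=0$, gives $B^*(\be)\leq E_1+C\delta$. This is a contradiction for small $\delta$.
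\end{proof}

\begin{proof}[Proof of Proposition \ref{body_exist}]
Before its first singular time the flow is a homotopy, so by (F1) and Lemma \ref{noconc} there is no singular time. By (F2) and the same lemma, there are diffeomorphisms $f_j$ such that $u(t_j)\circ f_j$ subconverges in $W^{1,p}(M)$, and hence uniformly, to a weakly conformal harmonic map $\bar u$. For large $j$, the map $\bar u\circ f_j^{-1}$ is homotopic to $u$. Its energy is at most $E(u,g)$.

Apply this to initial data whose energies tend to $B(\be)$. We get branched minimal immersions in $\cF$, of class $\be$, whose areas tend to $B(\be)$. They satisfy the hypotheses of (F2), and again they cannot concentrate. Their limit $v\in\cF$ is a branched minimal immersion of class $\be$ and area $B(\be)$. After reparametrisation it has the same action as $u_0$.

It remains to exclude branch points. Write $v=F\circ\pi$, where $F$ is prime, and hence an immersion, and $\pi$ is a branched covering. As $v$ is injective on $\pi_1$, so is $\pi$. Lift $\pi$ to the covering surface corresponding to $\pi_*\pi_1(M)$. The lift is a branched covering of closed surfaces that induces an isomorphism on $\pi_1$. It is therefore a homotopy equivalence and has degree one. Thus $\pi$ is unbranched.
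\end{proof}

Since $A$ is bounded below by a positive constant on $\La\setminus\{0\}$, a class can be split only finitely many times. Hence every $\al\in\La$ and every $\be\in[u_0]+\La$ has an \emph{optimal decomposition}, by which we mean an expression of the respective form
\begin{align}
\al&=\textstyle\sum_im_i\al_i, & A(\al)&=\textstyle\sum_im_iA(\al_i),\label{dec1}\\
\be&=\be'+\textstyle\sum_im_i\al_i, & B(\be)&=B(\be')+\textstyle\sum_im_iA(\al_i).\label{dec2}
\end{align}
Here the $\al_i\in\cP$ are distinct, the $m_i$ are positive integers, and $\be'$ is indecomposable. The sums may be empty. The gluing inequality constrains these decompositions as follows.

\begin{prop}\label{disjoint}
In every optimal decomposition, the spheres $S_{\al_i}$ are pairwise disjoint, and $S_{\al_i}$ is embedded whenever $m_i\geq2$. In \eqref{dec2}, they are also disjoint from any immersion realising $\be'$. In particular,
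$$\al_i\cdot\al_j=0\quad(i\neq j)\qquad\text{and}\qquad\be'\cdot\al_i=0.$$
\end{prop}

\begin{proof}
By \eqref{subadd}, the least area must be additive on every partial sum of an optimal decomposition. Thus $A(\al_i+\al_j)=A(\al_i)+A(\al_j)$ for $i\neq j$. This excludes $\al_j=-\al_i$, so the two spheres are different, and by Lemma \ref{glue} they are disjoint. If $m_i\geq2$, then $A(2\al_i)=2A(\al_i)$, and Lemma \ref{glue} applied to two copies of $\om_{\al_i}$ shows that $S_{\al_i}$ is embedded.

Finally, $B(\be'+\al_i)=B(\be')+A(\al_i)$. An incompressible minimal immersion cannot have image $S_{\al_i}$, since it would then factor through $S^2$. So Lemma \ref{glue} gives disjointness here as well.
\end{proof}

\subsection{Proofs of Theorem \ref{incomp} and Corollary \ref{ruled}}

\begin{proof}[Proof of Theorem \ref{incomp}]
By Proposition \ref{body_exist}, it suffices to produce indecomposable classes. The assertion about the flow then holds with $\delta=B^*(\be)-B(\be)$.

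Given $\be$, take an optimal decomposition \eqref{dec2} and put $\al=\sum_im_i\al_i$. By Proposition \ref{disjoint},
\begin{equation}\label{orth}
(\be-\al)\cdot\al=\be'\cdot\al=0.
\end{equation}
Under the hypothesis of (i) this forces $\al=0$, so $\be=\be'$ is indecomposable.

Under the hypothesis of (ii), the rank $s$ of $\La$ is positive. By \eqref{subadd}, for large $T$ there are at least $cT^s$ classes $\be$ with $B(\be)\leq T$. Each has the form $\be'+\al$, where $\be'$ is indecomposable, $B(\be')\leq T$ and $|\al|\leq CT$. For fixed $\be'$, equation \eqref{orth} confines $\al$ to a hyperplane in the span of $\La$, because $\be'$ is not orthogonal to $\La$. The points of $\La$ are uniformly separated, so this leaves at most $CT^{s-1}$ choices of $\al$, with $C$ independent of $\be'$. The number of classes $\be'$ that occur is therefore at least a fixed positive multiple of $T$.
\end{proof}

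\begin{proof}[Proof of Corollary \ref{ruled}]
Let $u_0$ be a section. It is incompressible. The group $\pi_2(N)$ is generated by the fibre, whose class $\varphi$ satisfies $\varphi\cdot\varphi=0$ and $[u_0]\cdot\varphi=1$. For $\al=k\varphi\neq0$ we have $([u_0]-\al)\cdot\al=k\neq0$. By Theorem \ref{incomp}(i), the class $[u_0]$ is realised by an immersion $u$.

The projection of $u$ to $M$ is homotopic to the identity, so $u$ is homotopic to a section. Two sections can be homotoped to agree outside a disc, and they then differ by a multiple of the fibre. Here that multiple is zero, because $[u]=[u_0]$. Hence $u$ is homotopic to $u_0$.
\end{proof}

\section{Counting least-area spheres}\label{count_sect}

For spheres, orthogonality alone is not enough, because a single embedded sphere may occur with any multiplicity. We show that if indecomposable classes are sparse, then almost every class lies in a cone on which $A$ is linear. The gluing inequality then forces the edges of such a cone to generate the whole lattice. Simple connectivity is not needed for this.

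\begin{prop}\label{count}
Suppose that $\La$ has rank $b\geq1$, that the intersection form is nondegenerate on its span, and that
\begin{equation}\label{summable}
\sigma:=\sum_{\al\in\cP}\frac1{A(\al)}<\infty.
\end{equation}
Then $\La$ has a $\Z$-basis represented by pairwise disjoint smoothly embedded spheres.
\end{prop}

\begin{proof}
Call a subset of $\La$ \emph{negligible} if it has $o(T^b)$ elements $\al$ with $A(\al)\leq T$, as $T\to\infty$. By \eqref{subadd}, the intersection of a nonempty open cone with a coset of a finite-index subgroup of $\La$ is not negligible.

Let $\nu(T)$ be the number of $\al\in\cP$ with $A(\al)\leq T$. Each such class contributes $1/T\leq1/A(\al)$ to $\nu(T)/T$. So \eqref{summable} and dominated convergence give
\begin{equation}\label{sublinear}
\nu(T)=o(T).
\end{equation}
A \emph{frame} will mean a $b$-tuple $F=(\al_1,\dots,\al_b)$ of pairwise orthogonal elements of $\cP$ with $\al_i\cdot\al_i\neq0$. Its members are linearly independent.

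\medskip
\emph{Step 1: Outside a negligible set, the classes in an optimal decomposition form a frame.}

Consider an optimal decomposition \eqref{dec1} with $A(\al)\leq T$. Its classes are pairwise orthogonal, by Proposition \ref{disjoint}. Suppose that $k$ of them have nonzero square and that the others span a subspace $W$ of dimension $j$. Then $W$ is totally isotropic, and it lies in the orthogonal complement of a nondegenerate $k$-dimensional subspace. Hence
$$k+2j\leq b.$$
A term $m_i\al_i$ satisfies $m_i\leq T/A(\al_i)$, so it can be chosen in at most $\sigma T$ ways. The $k$ terms of nonzero square can thus be chosen in at most $(\sigma T)^k$ ways. There are at most $\nu(T)^j$ choices of $W$. The sum of the remaining terms is a lattice point of $W$ with norm at most $CT$, so it has at most $CT^j$ possible values, with $C$ independent of $W$.

For given $(k,j)$, the number of classes $\al$ that arise is therefore at most
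$$C(\sigma T)^k\,\nu(T)^j\,T^j.$$
By \eqref{sublinear}, this is $o(T^b)$ unless $j=0$ and $k=b$.

\medskip
\emph{Step 2: Outside a negligible set, $A$ is additive on the whole cone of that frame.}

Call a frame $F$ \emph{flat} if
\begin{equation}\label{flat}
A\Big(\sum_im_i\al_i\Big)=\sum_im_iA(\al_i)
\end{equation}
for all positive integers $m_1,\dots,m_b$. For any frame $F$, let $\nu_F(T)$ be the number of positive integer vectors $m$ for which \eqref{flat} holds with both sides at most $T$. Then
\begin{equation}\label{dominate}
\frac{\nu_F(T)}{T^b}\leq\prod_{i=1}^b\frac1{A(\al_i)},
\end{equation}
and the sum of the right-hand side over all frames is at most $\sigma^b$.

If $F$ is not flat, then for some $m^0$ the left-hand side of \eqref{flat} is strictly smaller than the right. By subadditivity, the same is true whenever $m_i\geq m_i^0$ for all $i$. Every vector counted by $\nu_F(T)$ therefore has $m_i<m_i^0$ for some $i$, and so $\nu_F(T)=O(T^{b-1})$, with a constant depending on $F$. By \eqref{dominate} and dominated convergence,
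$$\sum_{F\text{ not flat}}\nu_F(T)=o(T^b).$$
Together with Step 1, this shows that every class outside a negligible set $Z$ is a combination of the members of a flat frame with positive integer coefficients. In particular, a flat frame exists.

\medskip
\emph{Step 3: A flat frame generates $\La$.}

Let $F=(\al_1,\dots,\al_b)$ be flat, and suppose that the subgroup $\La_F$ it generates has index $d>1$. The points of $\La\setminus\La_F$ in the open cone spanned by $F$ form a set that is not negligible. So one of them, say $\al$, lies outside $Z$. We can then write
$$\al=\sum_jm_j'\al_j'\qquad\text{and}\qquad d\al=\sum_im_i\al_i,$$
where $F'=(\al_1',\dots,\al_b')$ is a flat frame and all the coefficients are positive integers. Flatness of $F$ gives $A(2d\al)=2A(d\al)$. Evaluating $A(d\al)$ once with $F$ and once with $F'$, we find that
$$A(2d\al)=\sum_im_iA(\al_i)+\sum_jd\,m_j'A(\al_j').$$
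Thus $2d\al=\sum_im_i\al_i+\sum_jd\,m_j'\al_j'$ is an optimal decomposition, once equal classes have been collected.

Since $\al\notin\La_F$, some $\al_j'$ does not belong to $F$. By Proposition \ref{disjoint}, it is orthogonal to every $\al_i$. The $\al_i$ span, and the form is nondegenerate, so $\al_j'=0$. This is a contradiction, and therefore $\La_F=\La$.

\medskip
Finally, apply Proposition \ref{disjoint} to the optimal decomposition $\sum_i2\al_i$. It shows that the spheres $S_{\al_1},\dots,S_{\al_b}$ are embedded and pairwise disjoint.
\end{proof}

\subsection{A proof of Theorem \ref{spheres}(i)}

Let $N$ be simply connected and let $G$ be regular. Then all least-area spheres are immersed. By the Hurewicz theorem $\La=H_2(N;\Z)$, and the intersection form is unimodular. If the rank is zero then $N$ is a homotopy sphere, which is excluded by hypothesis.

Suppose that the sum in Theorem \ref{spheres}(i) is finite. The map $\al\mapsto S_\al$ is two-to-one on $\cP$, and $\Area(S_\al)=A(\al)$, so \eqref{summable} holds. Proposition \ref{count} provides pairwise disjoint embedded spheres whose classes form a basis of $H_2(N;\Z)$.

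The intersection form is diagonal in this basis, so each sphere has self-intersection $\pm1$. Its tubular neighbourhood is therefore diffeomorphic to the complement of a ball in $\CP$ or $\CPb$. Replacing these neighbourhoods by balls exhibits $N$ as $p\,\CP\,\#\,q\,\CPb\,\#\,X$, where $X$ is closed and simply connected with $H_2(X;\Z)=0$. Then $X$ is a homotopy sphere, contrary to the hypothesis. \qed

\appendix

\section{Regular metrics are generic}\label{generic_sect}

Condition (a) of Definition \ref{regular} is generic by Moore's bumpy metric theorem \cite{Mo1}; see \cite{Mo2} for the inclusion of nonorientable surfaces. The genericity of condition (b) is essentially contained in \cite[Theorem 41]{Wh2}, and for connected surfaces in \cite{Mo2}. For completeness we derive it, in the form we use, from two theorems of White:
\begin{enumerate}
\item[(W1)] For a generic metric, no simple minimal immersion of a closed surface has a nonzero Jacobi field \cite{Wh1}.
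\item[(W2)] For a generic metric in any conformal class, every simple minimal immersion of a closed surface is strongly self-transverse \cite[Theorem 2]{Wh2}. In dimension four, this means that its self-intersections are transverse double points.
\end{enumerate}

Consider the pairs $(G,F)$ in which $F$ is a simple $G$-minimal immersion without Jacobi fields, taken up to reparametrisation. By the implicit function theorem and second countability, they are covered by countably many continuous, locally unique families $G\mapsto F_G$, each defined on an open set of metrics. In each family, the requirement in (b) is an open condition on $G$. By (W1), it suffices to show that it is also dense.

By (W2), we may start from a metric $G$ for which $F=F_G$ has only transverse double points. We will perturb $G$ near each isoclinic double point, while keeping $F$ minimal.

Choose coordinates $(x,y)\in\R^2\times\R^2$ at the double point, in which the image of $F$ is $\{y=0\}\cup\{x=0\}$. Let $G_s=G+sh$, where $h$ is supported near the origin. At the origin, choose $h$ to vanish on each tangent plane and to pair the two planes by the matrix $\mathrm{diag}(1,0)$ in orthonormal bases. This matrix has nonzero complex linear and antilinear parts, whereas a multiple of an orthogonal matrix has at most one of these. So the planes are not isoclinic for $G_s$ when $s\neq0$ is small.

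The first variation of the $G_s$-area of the graph $y=\xi(x)$, at $\xi=0$, has the form $\int\langle H_s,\xi\rangle\,d\mu$. Here $H_s$ is supported near the origin and tends smoothly to zero with $s$. Add to $G_s$ the tensor
$$-\chi\,\langle k_s(x),y\rangle\,|dx|^2,\qquad k_s=\frac{2H_s}{\tr|dx|^2},$$
where the trace is taken in the induced metric on $\{y=0\}$, and $\chi$ is a cut-off function equal to one near the support of $H_s$. This cancels the first variation of the sheet $\{y=0\}$. On a graph $x=\zeta(y)$ the added tensor is quadratic in $d\zeta$. It therefore changes neither the induced metric nor the first variation of the sheet $\{x=0\}$.

Now make the corresponding correction with $x$ and $y$ exchanged. The resulting metrics tend to $G$ as $s\to0$. They keep $F$ minimal, and they agree with $G_s$ at the origin. This proves density.

\section{Metrics with finitely many least-area spheres}\label{finite_sect}

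Theorem \ref{spheres}(ii) follows from the next proposition, applied to one projective line in each summand $\CP$ or $\CPb$. By general position, the proposition also applies to every closed simply connected manifold of dimension at least five with torsion-free $H_2$.

\begin{prop}
Let $N$ be a closed simply connected manifold. Suppose that $H_2(N;\Z)$ is free, with a basis represented by pairwise disjoint embedded spheres $S_1,\dots,S_b$. Then there is a nonempty open set of metrics for which $N$ has exactly $b$ least-area spheres.
\end{prop}

\begin{proof}
If $b=0$, every map from $S^2$ is homotopic to a constant and there is nothing to prove.

Otherwise, choose a metric $G_0$ that agrees near each $S_i$ with a connection metric on its normal bundle. The projection $\pi_i$ onto $S_i$ is then a Riemannian submersion, and it is the nearest-point projection. Let $\sigma_i$ be the area form of $S_i$, and let $r$ be the distance to $S:=\bigcup_iS_i$. By de Rham's theorem, there are closed two-forms $\psi_i$ on $N$ that equal $\pi_i^*\sigma_i$ near $S_i$ and vanish near the other spheres.

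Let $h$ be a smooth function that equals $r^2$ near $S$ and is positive off $S$. Put $G=(1+Kh)G_0$. The maps $\pi_i$ are still the nearest-point projections. Near $S$, each of the $2^b$ forms $\sum_i\pm\psi_i$ has comass $(1+Kr^2)^{-1}$. If $K$ is large, then all of them have comass less than one everywhere off $S$. Each $S_i$ is calibrated, and the quadratic decay of the comass makes it strictly stable.

Let $G'$ be close to $G$. By the implicit function theorem, there are $G'$-minimal spheres $S_i'$ close to $S_i$. Write $\pi_i'$ and $\sigma_i'$ for their nearest-point projections and area forms. The form $(\pi_i')^*\sigma_i'$ is closed and decomposable, so its comass equals its norm. On a fixed tubular neighbourhood $U_i$ of $S_i$, this norm is $C^2$-close to $(1+Kr^2)^{-1}$. It equals one on $S_i'$, and its normal derivative there is given by the mean curvature, which vanishes. Hence it is less than one on $U_i\setminus S_i'$.

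Put $\lambda_i=\Area_{G'}(S_i')/\Area_G(S_i)$. On $U_i$, the form $(\pi_i')^*\sigma_i'-\lambda_i\psi_i$ is small and has zero period, so it equals $d\xi_i$ for a small one-form $\xi_i$. Take a fixed cut-off function $\chi_i$, supported in $U_i$ and equal to one near $S_i$, and set
$$\psi_i'=\lambda_i\psi_i+d(\chi_i\xi_i).$$
For $G'$ close enough to $G$, every form $\sum_i\pm\psi_i'$ has $G'$-comass at most one, with strict inequality off $\bigcup_iS_i'$.

Choosing the signs to match those of the integers $m_i$, we see that the infimum of the area in the class $\sum_im_i[S_i]$ is $\sum_i|m_i|\Area_{G'}(S_i')$. Any branched minimal immersion that attains this value is calibrated, so its image lies in $\bigcup_iS_i'$. The least-area spheres of $G'$ are therefore exactly $S_1',\dots,S_b'$.
\end{proof}

\end{document}
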